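# Gersten's conjecture fails with rational coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $n\ge 3$ we construct a two-dimensional regular local ring $A$ of residue characteristic $p$ and an element of infinite order in $K_n(A)$ that vanishes in $K_n(\operatorname{Frac}A)$. The same failure occurs in Milnor $K$-theory. We also disprove purity for $K_n$ when $n\ge4$, and we determine exactly which terms of the Gersten complex are rationally exact for all regular local rings. The simplest counterexamples are single explicit symbols.

## 1. Introduction

Let $A$ be a regular local ring with fraction field $F$. Gersten's conjecture ([Ge], [Q, §7, 5.10]) asserts the exactness of

$$0\to K_n(A)\to K_n(F)\to\bigoplus_{\operatorname{ht}\mathfrak p=1}K_{n-1}(\kappa(\mathfrak p))\to\bigoplus_{\operatorname{ht}\mathfrak p=2}K_{n-2}(\kappa(\mathfrak p))\to\cdots.\tag{$G_n$}$$

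Exactness at $K_n(A)$ is called *injectivity*, and exactness at $K_n(F)$ is called *purity*. There is an analogous conjecture for Milnor $K$-theory.

### Previous results

If $A$ contains a field, the conjecture is a theorem of Quillen [Q] and Panin [Pa]. Kerz [K] proved the Milnor version for rings containing an infinite field. Gillet and Levine [GiL] reduced the case of rings smooth over a discrete valuation ring to the case of discrete valuation rings. With finite coefficients the conjecture holds for such rings and for all unramified regular local rings [GeL, Sk].

For general $A$ the positive results concern low degrees. Dennis and Stein [DS] proved injectivity for $K_2$ of discrete valuation rings. Morrow [Mo] extended their method to show that $K_2(A)\to K_2(A[1/f])$ is injective, and $K_2(A[1/f])=K_2^M(A[1/f])$, when $f$ is a regular parameter and the residue field has more than five elements. A recent preprint of Li [Li, Theorem 3.1] proves injectivity and purity for $K_2$ of every regular local ring. Rationally, Adams operations give exactness at all terms involving $K_0$, $K_1$ or $K_2$ (Soulé [So]; see also [GS]).

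The first counterexamples appeared in 2026. Feld [F] disproved injectivity for $K_2(-;\mathbb Z/3)$. Two preprints of OpenAI [O1, O2] disproved integral injectivity for $K_5$ and $K_3$ in residue characteristic $5$. The class in [O2] is detected modulo $5$, and that paper notes that this determines neither its order nor its image in $K_3(A)\otimes\mathbb Q$.

It thus remained possible that Gersten's conjecture fails only by torsion at the residue characteristic. To my knowledge, the rational conjecture was open, and so was purity, even integrally.

### New results

We disprove both.

**Theorem A.** Let $A_m$ be the localisation of
$$\mathbb Z[x_1,y_1,\dots,x_m,y_m,z]\big/\big(1+x_1y_1+\dots+x_my_m-z(1-z)\big)$$
at $(3,x_1,y_1,\dots,x_m,y_m,z+1)$. It is regular of dimension $2m+1$. Let $F_m$ be its fraction field.

(a) The symbol
$$\Big\{\frac{1+y_1}{x_1-1},\ \frac{1+x_1y_1}{1-x_1},\ z^2\Big\}\in K_3^M(A_1)$$
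vanishes in $K_3^M(F_1)$ and has infinite order in $K_3(A_1)$.

(b) The symbol $\{1+x_1y_1,\ x_1,\ z^2,\ x_2\}\in K_4^M(F_2)$ has zero residue at every height one prime of $A_2$. No nonzero multiple of its image in $K_4(F_2)$ comes from $K_4(A_2)$.

**Theorem B.** Let $p$ be a prime and $n\ge3$. There exist a regular local ring $A$, essentially of finite type over $\mathbb Z$ and of residue characteristic $p$, a regular parameter $f$, and an element of infinite order in
$$\ker\big(K_n(A)\to K_n(A[1/f])\big).$$
It keeps infinite order over the henselisation $A^h$, the strict henselisation $A^{sh}$, and their completions. Moreover:

(a) One can take $\dim A=2$. In this example $K_n^M(A)_{\mathbb Q}\to K_n^M(F)_{\mathbb Q}$ is not injective either.

(b) Alternatively, one can take $\dim A=n$ and residue field $\mathbb F_p$. For $n=3$ the ring is
$$\big(\mathbb Z[x,y,z]/(xy-z^2-p)\big)_{(p,x,y,z)},$$
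and the kernel of $K_3(A^{sh})\to K_3(\operatorname{Frac}A^{sh})$ has infinite rank.

**Theorem C.** Fix a prime $p$. The complex $(G_n)\otimes\mathbb Q$ is exact at a given term, for all regular local rings of residue characteristic $p$, precisely in the following cases.

| Term | Always rationally exact if and only if |
|---|---|
| $K_n(A)$ | $n\le2$ |
| $K_n(F)$ | $n\le3$ |
| $\bigoplus_{\operatorname{ht}\mathfrak p=c}K_q(\kappa(\mathfrak p))$, for a fixed $c\ge1$ | $q\le2$ |

For every $c\ge0$ and $q\ge4$, there is also such a ring whose Gersten complex in Milnor $K$-theory is not rationally exact at $\bigoplus_{\operatorname{ht}\mathfrak p=c}K_q^M(\kappa(\mathfrak p))$.

The "if" statements are essentially due to Soulé. The converses are new. All our rings are ramified, and the conjecture for discrete valuation rings remains open.

### Method

We push a class in $K_3$ of a number field forward from a subscheme that splits after a ramified base change. Pushing forward from such a divisor is the starting point of [F] and [O2], and a Fermat equation like the one in §5 occurs in [O1]. What is new is the method of detection, which combines the archimedean place with the prime $p$.

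The Beilinson regulator turns our class into a singular cohomology class of the complex fibre (§3). We must then show that this class survives on every étale neighbourhood of a point of characteristic $p$. It survives because inertia at $p$ moves it, so that it has a nonzero image in the vanishing cycles at that point (§4).

## 2. Notation

For a noetherian scheme $Y$ of finite dimension, let $\mathcal M^c=\mathcal M^c(Y)$ be the category of coherent sheaves with support of codimension at least $c$. We tensor Quillen's spectral sequence [Q, §7.5] with $\mathbb Q$ and index it as follows:
$$E_1^{c,q}(Y)=K_q(\mathcal M^c/\mathcal M^{c+1})_{\mathbb Q}=\bigoplus_{x\in Y^{(c)}}K_q(\kappa(x))_{\mathbb Q},\qquad d_r:E_r^{c,q}\to E_r^{c+r,q-1}.$$
It converges to $K_q(Y)_{\mathbb Q}$ when $Y$ is regular. It is contravariant for flat morphisms, and it commutes with filtered limits of schemes with flat affine transition maps.

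For $Y=\operatorname{Spec}A$ and $c\ge1$, the group $E_2^{c,q}$ is the homology of $(G_{c+q})\otimes\mathbb Q$ at the term of height $c$. The homology at $K_q(F)_{\mathbb Q}$ is $E_2^{0,q}/E_\infty^{0,q}$.

An element $\xi\in K_q(\mathcal M^m)$, with $m\ge1$, defines a class $[\xi]\in E_2^{m,q}$ on which all differentials vanish. The localisation sequence of $\mathcal M^m/\mathcal M^{m+1}\subset\mathcal M^{m-1}/\mathcal M^{m+1}$ shows that
$$[\xi]=0\iff \xi\text{ maps to }0\text{ in }K_q(\mathcal M^{m-1}/\mathcal M^{m+1})_{\mathbb Q}.\tag{2.1}$$

For units $t_1,\dots,t_e$ we write $\{\mathbf t\}$ for their product in $K_e$. We write $[\mathbf t]=[t_1]\cup\dots\cup[t_e]$ for the product of their Kummer classes in singular or $\ell$-adic cohomology. Both products are $1$ when $e=0$.

## 3. A regulator on the Gersten complex

Let $V$ be a smooth quasi-projective complex scheme and $W\subset V$ a closed subset. Put $\mathbb R(j)=(2\pi i)^j\mathbb R$, and let $\mathrm{Fil}$ denote the Hodge filtration. We use three standard facts about Deligne–Beilinson cohomology.

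**(D1)** [Be, EV] There is a natural exact sequence
$$\mathrm{Fil}^wH^k_W(V,\mathbb C)\to H^k_W(V,\mathbb C/\mathbb R(w))\xrightarrow{\ \iota\ }H^{k+1}_{\mathcal D,W}(V,\mathbb R(w)).$$
There is a multiplicative map $b\mapsto b_B$ to singular cohomology, and $\iota(a)\cup b=\pm\iota(a\cup b_B)$.

**(D2)** [Gi, §2], [Be, §2] There are Chern characters $\mathrm{ch}_j:K_q^W(V)\to H^{2j-q}_{\mathcal D,W}(V,\mathbb R(j))$, natural in $(V,W)$. The total Chern character is compatible with multiplication by $K_*(V)$. For a unit $t$ we have $\mathrm{ch}_1(t)_B=\pm[t]$. For $Z$ smooth of codimension $m$ we have $\mathrm{ch}_m([\mathcal O_Z])_B=\mathrm{cl}(Z)$ in $H_Z^{2m}(V,\mathbb R(m))$.

**(D3)** [Bo, Bu] Put $\mathrm{reg}=\mathrm{ch}_2:K_3(\mathbb C)\to\mathbb C/\mathbb R(2)\cong\mathbb R(1)$. Complex conjugation changes its sign. For a number field $L$, the rank of $K_3(L)$ is the number of complex places. An element $\alpha\in K_3(L)$ is torsion if and only if $\mathrm{reg}(\sigma\alpha)=0$ for all $\sigma:L\to\mathbb C$.

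We also need the following bound:
$$\operatorname{codim}W\ge c\ \Longrightarrow\ \mathrm{Fil}^aH^k_W(V,\mathbb C)=0\quad\text{for }a>k-c.\tag{3.1}$$
To prove it, stratify $W$ by smooth pieces $W'$ of codimension $c'\ge c$. Such a piece contributes $H^{k-2c'}(W')(-c')$, whose $\mathrm{Fil}^a$ vanishes for $a>k-c'$. The bound follows because $\mathrm{Fil}^a$ is exact on mixed Hodge structures [De].

**Proposition 3.1.** Let $Z_i\subset V$ be finitely many smooth closed subschemes of pure codimension $m\ge1$. Let $\alpha_i\in K_3(\mathbb C)$, and let $t_1,\dots,t_e$ be units on $V$. Put
$$\xi=\sum_i\alpha_i\cdot\{\mathbf t\}\cdot[\mathcal O_{Z_i}]\in K_{3+e}(\mathcal M^m(V)).$$
If $[\xi]=0$ in $E_2^{m,3+e}(V)$, then the class
$$\gamma=\sum_i\mathrm{reg}(\alpha_i)\,\mathrm{cl}(Z_i)\cup[\mathbf t]$$
vanishes in $H^{2m+e}(V,\mathbb C)$.

*Proof.* Put $Z=\bigcup Z_i$, $k=2m+e$ and $w=m+e+2$. The formula for $\xi$ defines an element of $K_{3+e}^Z(V)$. The formula for $\gamma$ defines an element
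$$\tilde\gamma\in H^k_Z(V,\mathbb R(w-1))\cong H^k_Z(V,\mathbb C/\mathbb R(w)).$$

The classes $\alpha_i$ and $t_j$ are pulled back from a point and from $\mathbb G_m$. For degree reasons, $\mathrm{ch}(\alpha_i)=\mathrm{ch}_2(\alpha_i)$ and $\mathrm{ch}(t_j)=\mathrm{ch}_1(t_j)$. So (D1) and (D2) give
$$\mathrm{ch}_w(\xi)=\pm\iota(\tilde\gamma).$$

Suppose $[\xi]=0$. By (2.1) and continuity of $K$-theory, there are a closed set $T$ of codimension at least $m+1$ and a closed set $W\supset Z$ of codimension at least $m-1$ such that $\xi$ vanishes in $K_{3+e}^{W\setminus T}(V\setminus T)_{\mathbb Q}$. Hence $\iota(\tilde\gamma)$ vanishes in $H^{k+1}_{\mathcal D,W\setminus T}(V\setminus T,\mathbb R(w))$.

Since $w>k-(m-1)$, the bound (3.1) shows that $\iota$ is injective for this pair. Thus $\tilde\gamma$ vanishes in $H^k_{W\setminus T}(V\setminus T,\mathbb C)$. In particular, $\gamma$ vanishes on $V\setminus T$.

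It follows that $\gamma$ lies in the image of $H^k_T(V,\mathbb C)$. It also lies in $\mathrm{Fil}^{m+e}$. By strictness it comes from $\mathrm{Fil}^{m+e}H^k_T(V,\mathbb C)$. This group is zero by (3.1), because $m+e>k-(m+1)$. ∎

## 4. Classes that survive on every étale neighbourhood

Fix primes $\ell\ne p$, and fix a strict henselisation of $\mathbb Z_{(p)}$ inside $\overline{\mathbb Q}\subset\mathbb C$. Let $\overline{\mathbb F}$ be its residue field, and let $I\subset\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ be the corresponding inertia group. Cohomology without specified coefficients is étale cohomology with coefficients in $\mathbb Q_\ell$. We omit Tate twists, on which $I$ acts trivially.

We recall the formalism of [SGA7, XIII]. For $X$ of finite type over $\mathbb Z_{(p)}$, there is an $I$-equivariant triangle
$$\mathbb Q_\ell\to R\Psi_X\to R\Phi_X$$
on $X_{\overline{\mathbb F}}$. It commutes with smooth pullback, and $R\Phi_X$ vanishes where $X$ is smooth. There is a functorial, multiplicative, equivariant map
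$$H^*(X_{\overline{\mathbb Q}})\to H^*(X_{\overline{\mathbb F}},R\Psi_X),$$
which is an isomorphism when $X$ is proper.

In particular, if $S$ is smooth over $\mathbb Z_{(p)}$ and $S'\to S_{\overline{\mathbb F}}$ is étale, we obtain an $I$-invariant ring homomorphism
$$\mathrm{sp}_{S'}:H^*(S_{\overline{\mathbb Q}})\to H^*(S').$$
It preserves the Kummer classes of units on $S$.

**Proposition 4.1.** Let $P$ be proper over $\mathbb Z_{(p)}$ and smooth outside one point $o\in P(\mathbb F_p)$. Let $S$ be smooth over $\mathbb Z_{(p)}$, and let
$$\gamma\in H^*((P\times S)_{\overline{\mathbb Q}})=H^*(P_{\overline{\mathbb Q}})\otimes H^*(S_{\overline{\mathbb Q}}).$$
Assume that, for every nonempty étale $S'\to S_{\overline{\mathbb F}}$, the class $(1\otimes\mathrm{sp}_{S'})(\gamma)$ is not fixed by $I$. Then $\gamma$ is nonzero on $U_{\overline{\mathbb Q}}$ for every étale $U\to P\times S$ whose image meets $o\times S_{\mathbb F_p}$.

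*Proof.* The complex $R\Phi_P$ is supported at $o$. Call its stalk $\Phi$. By properness there is an equivariant exact sequence
$$H^*(P_{\overline{\mathbb F}})\to H^*(P_{\overline{\mathbb Q}})\xrightarrow{\ \nu\ }H^*(\Phi).$$
So $I$ acts trivially on $\ker\nu$.

Let $S'\subset U_{\overline{\mathbb F}}$ be the preimage of $o\times S_{\overline{\mathbb F}}$. It is nonempty and étale over $S_{\overline{\mathbb F}}$. Since $U\to P$ is smooth, $R\Phi_U|_{S'}$ is the constant complex $\Phi$. Consider the composite
$$H^*((P\times S)_{\overline{\mathbb Q}})\to H^*(U_{\overline{\mathbb Q}})\to H^*(S',R\Psi_U)\to H^*(S',R\Phi_U)=H^*(\Phi)\otimes H^*(S').$$
By multiplicativity and functoriality for the two projections, it equals $\nu\otimes\mathrm{sp}_{S'}$.

If $\gamma$ vanished on $U_{\overline{\mathbb Q}}$, then $(1\otimes\mathrm{sp}_{S'})(\gamma)$ would lie in $\ker\nu\otimes H^*(S')$. It would therefore be fixed by $I$, contrary to the assumption. ∎

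**Lemma 4.2.** Let $C$ be a smooth proper connected $\overline{\mathbb F}$-scheme of dimension $j\in\{0,1\}$. Let $S'\to C\times\mathbb G_m^e$ be étale and nonempty, and let $t_1,\dots,t_e$ be the coordinates on $\mathbb G_m^e$. Then
$$H^j(C)\to H^{j+e}(S'),\qquad h\mapsto h\cup[\mathbf t],$$
is injective.

*Proof.* After shrinking, $S'$ is finite étale over a dense open subset of $C\times\mathbb G_m^e$. The trace map reduces us to that open subset. Successive residues along $t_e=0,\dots,t_1=0$ send $h\cup[\mathbf t]$ to the restriction of $\pm h$ to a dense open subset of $C$. This restriction is injective on $H^j$. ∎

## 5. The main construction

We define two families of data $(X,S_0,O,Z_0,m)$. In both, $O$ is a discrete valuation ring whose fraction field $L$ is a number field. The subscheme $Z_0\subset X\times S_0$ is closed of codimension $m$ and smooth over $O$. Products are taken over $\mathbb Z_{(p)}$.

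**Quadrics.** For $m\ge1$ put
$$X=\operatorname{Spec}\mathbb Z_{(p)}[x_1,y_1,\dots,x_m,y_m,z]\Big/\Big(\sum x_iy_i-z^2-p\Big),\qquad S_0=\operatorname{Spec}\mathbb Z_{(p)}.$$
Let $O=\mathbb Z_{(p)}[\sqrt{-p}]$ and $Z_0=\{x_1=\dots=x_m=0\}\cong\mathbb A^m_O$.

**Fermat curves.** Let $m=1$. Let $d=3$ if $p\neq3$, and $d=4$ if $p=3$. Put
$$X=\operatorname{Spec}\mathbb Z_{(p)}[u,v]/(u^d+v^d-p),\qquad S_0=\operatorname{Spec}\mathbb Z_{(p)}[a,b]/(a^d+b^d-1).$$
Let $O=\mathbb Z_{(p)}[\varpi]/(\varpi^d-p)$ and $Z_0=\{bu=av\}$. Then $Z_0\cong S_0\otimes O$, by the mutually inverse substitutions $(u,v)=(\varpi a,\varpi b)$ and $\varpi=a^{d-1}u+b^{d-1}v$.

In both families, let $o$ be the origin of $X_{\mathbb F_p}$ and let $P$ be the projective closure of $X$. The Jacobian criterion shows that $P$ is smooth over $\mathbb Z_{(p)}$ outside $o$, including when $p=2$. At $o$, the defining equation is congruent to $-p$ modulo the square of the maximal ideal of the ambient space. So $X$ is regular.

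In both families, $L$ has exactly one pair $\sigma,\bar\sigma$ of non-real embeddings. By localisation and (D3), $K_3(O)_{\mathbb Q}=K_3(L)_{\mathbb Q}$ is one-dimensional. Choose any $\alpha\in K_3(O)$ of infinite order.

For $e\ge0$ put
$$S=S_0\times\mathbb G_m^e,\qquad Y=X\times S,\qquad Z=Z_0\times\mathbb G_m^e,\qquad q=3+e.$$
Let $\xi\in K_q(\mathcal M^m(Y))$ be the pushforward of $\alpha\cdot\{\mathbf t\}\in K_q(Z)$.

**Theorem 5.1.** Let $A$ be the local ring of $Y$ at any point of $o\times S_{\mathbb F_p}$. Then $[\xi]\ne0$ in $E_2^{m,q}(A^{sh})$. Hence $[\xi]$ is also nonzero in $E_2^{m,q}(A^h)$ and $E_2^{m,q}(A)$.

*Proof.* The scheme $Z_{\overline{\mathbb Q}}$ is the disjoint union of subvarieties $Z_\rho$, indexed by the embeddings $\rho$ of $L$. Put
$$\delta=\mathrm{cl}(Z_\sigma)-\mathrm{cl}(Z_{\bar\sigma}).$$
Taking closures extends $\delta$ to $(P\times S)_{\overline{\mathbb Q}}$.

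**Step 1. The class $\delta\cup[\mathbf t]$ satisfies the hypothesis of Proposition 4.1.**

Consider first the quadrics. The closures in $P_{\overline{\mathbb Q}}$ of $\{x_1=\dots=x_m=0,\ z=\pm\sqrt{-p}\}$ are two $m$-planes in a smooth quadric of dimension $2m$. They meet in dimension $m-1$, so they belong to different rulings and have different classes [SGA7, XII]. Thus $\delta$ is a nonzero element of $H^{2m}(P_{\overline{\mathbb Q}})$.

Since $p$ ramifies in $L$, some $\tau\in I$ exchanges the two planes, and $\tau\delta=-\delta$. Lemma 4.2 with $j=0$ shows that $[\mathbf t]\neq0$ on every $S'$. So $\delta\otimes[\mathbf t]$ is not fixed by $\tau$.

Now consider the Fermat curves. Let $C$ be the projective closure of $S_0$, which is smooth over $\mathbb Z_{(p)}$. Let $\zeta=e^{2\pi i/d}$. Define $g\in\operatorname{Aut}(C_{\overline{\mathbb Q}})$ and an isomorphism $\phi:C_{\overline{\mathbb Q}}\to P_{\overline{\mathbb Q}}$ by
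$$g(a,b)=(\zeta a,\zeta b),\qquad\phi(a,b)=(p^{1/d}a,\ p^{1/d}b).$$
Let $\Gamma_j$ be the class of the graph of $\phi g^j$. Up to sign, $\delta$ is the pullback of $\Gamma_1-\Gamma_{-1}$.

The polynomial $T^d-p$ is Eisenstein and $p\nmid d$. So some $\tau\in I$ fixes $\zeta$ and satisfies $\tau\Gamma_j=\Gamma_{j+1}$ for all $j$. Then $\tau\delta-\delta$ comes, up to sign, from $\Gamma_2-\Gamma_1-\Gamma_0+\Gamma_{-1}$. As a correspondence from $H^1(P_{\overline{\mathbb Q}})$ to $H^1(C_{\overline{\mathbb Q}})$, this class acts by
$$(g^*)^{-1}\,(g^*-1)\,\big((g^*)^2-1\big)\,\phi^*.$$

The holomorphic form $a^{d-3}\,da/b^{d-1}$ is an eigenvector of $g^*$ with eigenvalue $\zeta^{-1}\ne\pm1$. So this map is nonzero. Hence the Künneth component of the correspondence in $H^1(P_{\overline{\mathbb Q}})\otimes H^1(C_{\overline{\mathbb Q}})$ is nonzero. Smooth proper base change identifies $H^1(C_{\overline{\mathbb Q}})$ with $H^1(C_{\overline{\mathbb F}})$. Lemma 4.2 with $j=1$ now gives
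$$(1\otimes\mathrm{sp}_{S'})\big((\tau\delta-\delta)\cup[\mathbf t]\big)\ne0$$
for every nonempty $S'$, as required.

**Step 2. Conclusion.**

Suppose that $[\xi]=0$ over $A^{sh}$. By continuity, $[\xi]=0$ in $E_2^{m,q}(U)$ for some affine étale $U\to Y$ whose image meets $o\times S_{\mathbb F_p}$. By flat pullback, $[\xi]=0$ in $E_2^{m,q}(U_{\mathbb C})$.

By flat base change and the projection formula, the pullback of $\xi$ to $U_{\mathbb C}$ is
$$\sum_\rho\rho(\alpha)\cdot\{\mathbf t\}\cdot[\mathcal O_{Z_\rho}].$$
By (D3), $\mathrm{reg}(\rho\alpha)=0$ for real $\rho$, and $\mathrm{reg}(\sigma\alpha)=-\mathrm{reg}(\bar\sigma\alpha)\neq0$. Proposition 3.1 therefore gives
$$\delta\cup[\mathbf t]=0\quad\text{in }H^{2m+e}(U(\mathbb C),\mathbb C).$$
By the comparison between singular and étale cohomology, $\delta\cup[\mathbf t]$ vanishes in $H^{2m+e}(U_{\overline{\mathbb Q}})$. This contradicts Step 1 and Proposition 4.1. ∎

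## 6. Proofs of Theorems B and C

A rational $K$-theory class has *weight* $w$ if each Adams operation $\psi^k$ multiplies it by $k^w$. We use two known results.

**(W1)** [So, Théorèmes 1 and 2], [NS] If $R$ is a local ring, $K_q(R)_{\mathbb Q}$ is a direct sum of parts of weight at most $q$. If $R$ is a field, or is local with infinite residue field, the part of weight $q$ is $K_q^M(R)_{\mathbb Q}$. In particular, $K_q$ of a field is rationally of pure weight $q$ for $q\le2$.

**(W2)** [So, Théorème 4] For a regular scheme, the spectral sequence of §2 decomposes by weight, compatibly with its abutment. A class of weight $j$ in $K_q(\kappa(x))_{\mathbb Q}$, with $x$ of codimension $c$, has weight $c+j$ in $E_1^{c,q}$.

For a regular local ring it follows that:

- $E_r^{c,q}$ has weights at most $c+q$, and has pure weight $c+q$ if $q\le2$;
- $E_\infty^{c,q}$ has weights at most $q$.

The class $\alpha$ has weight $2$, since $\mathrm{ch}_2$ detects all of $K_3(L)_{\mathbb Q}$. So the class $[\xi]$ of Theorem 5.1 has weight $m+2+e=m+q-1$.

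### Proof of Theorem B

Take $m=1$ and $e=n-3$. No differential $d_r$ with $r\ge2$ enters the column $c=1$. By Theorem 5.1, $[\xi]$ is therefore nonzero in $E_\infty^{1,n}$. So the image of $\xi$ has infinite order in $K_n(A)$, $K_n(A^h)$ and $K_n(A^{sh})$.

The class is supported on the regular divisor $Z$, defined by $f=x_1$ or by $f=bu-av$. Thus $f$ is a regular parameter, and $\xi$ vanishes over $A[1/f]$.

Let $B$ be $A^h$ or $A^{sh}$. It is excellent, so $\widehat B$ is a filtered colimit of smooth $B$-algebras [Po]. Each of these has a point over the residue field of $B$, and hence a retraction onto $B$ by Hensel's lemma. So $K_n(B)\to K_n(\widehat B)$ is injective. This proves the assertion about completions.

For (a), use the Fermat family and the generic point of $o\times S_{\mathbb F_p}$. Then $A$ has dimension two and infinite residue field. Since $[\xi]$ has weight $n$, the weight $n$ component of $\xi$ in $K_n(A)_{\mathbb Q}$ is nonzero. It vanishes over $F$. By (W1), it is a nonzero element of $\ker\big(K_n^M(A)_{\mathbb Q}\to K_n^M(F)_{\mathbb Q}\big)$.

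For (b), use the quadric with $m=1$ and the point $(o,1,\dots,1)$. It remains to prove the assertion about infinite rank when $n=3$.

Let $N\geq3$ be prime to $p$, and put $E=\mathbb Q(\mu_N)$. Then $Y'=Y\otimes\mathbb Z[\mu_N]$ is an étale neighbourhood of $o$. Let $M$ be the $(-1)$-eigenspace of $\operatorname{Gal}(LE/E)$ in
$$K_3(O\otimes\mathbb Z[\mu_N])_{\mathbb Q}=K_3(LE)_{\mathbb Q}.$$
By (D3), $\dim M=[E:\mathbb Q]/2$. Pushforward from $Z\otimes\mathbb Z[\mu_N]$ maps $M$ to the kernel of $K_3(A^{sh})_{\mathbb Q}\to K_3(\operatorname{Frac}A^{sh})_{\mathbb Q}$. We show that this map is injective.

Suppose that a nonzero $\alpha'\in M$ maps to zero. Then its class vanishes in $E_\infty^{1,3}(A^{sh})\subset E_2^{1,3}(A^{sh})$. So it vanishes in $E_2^{1,3}(U)$ for some affine étale neighbourhood $U\to Y'$ of $o$. Choose $\rho:LE\to\mathbb C$ with $\mathrm{reg}(\rho\alpha')\neq0$. The two extensions of $\rho|_E$ to $LE$ give opposite regulators, so Proposition 3.1 shows that $\delta$ vanishes on $U_{\mathbb Q}\otimes_{E,\rho}\overline{\mathbb Q}$.

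The Galois conjugates of this scheme cover $U_{\overline{\mathbb Q}}$, and the Galois group preserves the line spanned by $\delta$. So $\delta$ vanishes on $U_{\overline{\mathbb Q}}$. This contradicts Proposition 4.1 and Step 1 above. Letting $N$ grow completes the proof. ∎

### Proof of Theorem C

*Exactness.* Let $r\ge2$. If $q\le3$, then $d_r$ vanishes on $E_r^{c,q}$, because its target has pure weight $c+r+q-1>c+q$. Taking $c=0$ gives purity for $n\le3$.

If $q\le2$, no nonzero $d_r$ enters $E_r^{c,q}$, because its source has weights at most $c-r+q+1<c+q$. So $E_2^{c,q}=E_\infty^{c,q}$. For $c\ge1$ this group has pure weight $c+q>q$, and hence is zero. This gives the last row of the table. It also gives injectivity for $n\le2$, since the kernel is filtered by the groups $E_\infty^{c,n}$ with $c\ge1$.

*Failure of exactness.* The first row is Theorem B. The last row is Theorem 5.1 for the quadric with $m=c$ and $e=q-3$.

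For the remaining assertions, take a quadric with $m\ge2$. The nonzero class $[\xi]\in E_2^{m,q}(A)$ has weight $m+q-1>q$, so it vanishes in $E_\infty$. It must therefore be hit by a differential
$$d_r:E_r^{m-r,q+1}\to E_r^{m,q},\qquad r\ge2.$$
The source has weights at most $m+q+1-r$, which forces $r=2$. Thus there is a class $\beta$ of the top weight $m+q-1$ with
$$\beta\in E_2^{m-2,q+1}(A),\qquad d_2\beta=[\xi]\neq0.$$

For $m=2$, the class $\beta\in K_{q+1}(F)_{\mathbb Q}$ has zero residues and does not come from $K_{q+1}(A)_{\mathbb Q}$. Since $q\ge3$ is arbitrary, purity fails in every degree $n\ge4$.

Finally, the map from Milnor to Quillen $K$-theory of fields respects transfers and, up to sign, residues. By (W1), the top weight part of the complex $E_1$ is therefore the rational Gersten complex in Milnor $K$-theory, without its augmentation. The class $\beta$ shows that the augmented Milnor complex is not exact at $\bigoplus_{\operatorname{ht}\mathfrak p=m-2}K^M_{q+1}(\kappa(\mathfrak p))_{\mathbb Q}$. ∎

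## 7. Proof of Theorem A

The substitution $(x_i,y_i,z)\mapsto(-2x_i,\,2y_i,\,2z-1)$ identifies $A_m$ with the local ring at $o$ of the quadric of §5, for $p=3$ and $e=0$. We keep the coordinates of Theorem A. Thus $O=\mathbb Z_{(3)}[z]/(z^2-z+1)$ and $Z=\{x_1=\dots=x_m=0\}$.

We use Dennis–Stein symbols with the conventions of [Mo, §3]. The element $\langle a,b\rangle\in K_2$ is defined when $1+ab$ is a unit. It equals $\{-a,1+ab\}$ if $a$ is a unit, and $\{1+ab,b\}$ if $b$ is a unit. It satisfies
$$\langle a,b\rangle+\langle a',b\rangle=\langle a+a'+aa'b,\,b\rangle.$$

### Part (a)

Write $x=x_1$ and $y=y_1$. Let $X^\circ\subset X$ be the open set where $1+xy=z(1-z)$ is invertible. It contains $Z\cong\mathbb A^1_O$. Put
$$\theta=\langle y,x\rangle\cdot\{z^2\}\in K_3(X^\circ).$$

Let $h=(1+y)/(x-1)\in A_1^\times$. Then $1-hx=(1+xy)/(1-x)$, and in $K_2(A_1)$ we have
$$\langle y,x\rangle=\langle-h,x\rangle+\langle-1,x\rangle=\{h,1-hx\}.$$
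So $\theta$ restricts to the symbol in the theorem.

In $K_2^M(F_1)$ we have
$$\{h,1-hx\}=-\{x,1-hx\}=\{1+xy,x\}=\{z(1-z),x\}.$$
The Steinberg relation and skew-symmetry give
$$\{z(1-z),x,z^2\}=2\{z,x,z\}+2\{1-z,x,z\}=0.\tag{7.1}$$
So the symbol vanishes in $K_3^M(F_1)$.

The identity (7.1) also shows that $\theta$ vanishes on $X^\circ\setminus Z$. By localisation and homotopy invariance,
$$\theta\text{ is the pushforward of some }\alpha\in K_3(Z)=K_3(O).\tag{7.2}$$

We claim that $\alpha$ has infinite order. Granting this, $\theta$ is the class $\xi$ of §5 for this choice of $\alpha$. The proof of Theorem B then shows that it has infinite order in $K_3(A_1)$.

To prove the claim, it suffices to show that $\mathrm{ch}_3(\theta)\ne0$ on the complex surface $V=X^\circ_{\mathbb C}$. We restrict to the analytic Deligne cohomology of the open set $N=\{\operatorname{Re}z>0\}\subset V(\mathbb C)$. Since $N$ has complex dimension two,
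$$H^3_{\mathcal D}(N,\mathbb R(3))=H^2(N,\mathbb C/\mathbb R(3)).$$

The holomorphic $2$-form underlying $\mathrm{ch}_2\langle y,x\rangle$ is, up to sign,
$$\omega=d\log(1+xy)\wedge d\log x=\frac{dy\wedge dx}{1+xy},$$
as one checks on the dense open set $x\neq0$. On $N$, the class $\mathrm{ch}_1(z^2)$ is represented, up to sign, by the holomorphic function $2\log z$. The formula for the product in the Deligne complex [EV, §1] then shows that $\mathrm{ch}_3(\theta)|_N$ is the de Rham class of $\pm2\log(z)\,\omega$.

Consider the $2$-sphere $\Sigma\subset N$ given by
$$z=\tfrac12+is,\qquad y=-\bar x,\qquad |x|^2+s^2=\tfrac34\qquad(s\in\mathbb R).$$
On $\Sigma$ we have $1+xy=\frac14+s^2$. Integrating first over $\arg x$ gives
$$\int_\Sigma\log(z)\,\omega=\pm2\pi i\int_{-\sqrt3/2}^{\sqrt3/2}\Big(\tfrac12\log\big(\tfrac14+s^2\big)+i\arctan2s\Big)\frac{2s\,ds}{\frac14+s^2}.$$
The first summand of the integrand is odd. So the integral equals
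$$\mp2\pi\int_{-\sqrt3/2}^{\sqrt3/2}\frac{2s\arctan 2s}{\frac14+s^2}\,ds.$$
This integrand is positive for $s\neq0$. The result is a nonzero real number, so it is nonzero modulo $\mathbb R(3)=i\mathbb R$. This proves the claim and part (a).

### Part (b)

Let $\beta=\{1+x_1y_1,x_1,z^2,x_2\}$. Its entries are units at every height one prime other than $(x_1)$ and $(x_2)$. The residue at $(x_1)$ vanishes because the first entry reduces to $1$. The residue at $(x_2)$ vanishes by (7.1).

In Quillen $K$-theory, $\beta$ is the restriction of
$$\langle y_1,x_1\rangle\cdot\{z^2\}\cdot\{x_2\}\in K_4(A_2[1/x_2]).$$
The boundary of this element in $K_3(A_2/x_2)$ is $\pm\langle y_1,x_1\rangle\cdot\{z^2\}$. This is the pullback of $\pm\theta$ along the flat map $\operatorname{Spec}(A_2/x_2)\to X^\circ$. By (7.2), it is the pushforward of $\pm\alpha$ from $A_2/(x_1,x_2)$.

Now consider the exact sequence
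$$K_4(A_2)\to K_4(F_2)\xrightarrow{\ \partial\ }K_3(\mathcal M^1(A_2)).$$
We have shown that $\partial\beta$ is the image of $\pm\xi$, where $\xi\in K_3(\mathcal M^2(A_2))$ is the class of §5 for $m=2$. By Theorem 5.1 and (2.1), this image has infinite order even in $K_3(\mathcal M^1/\mathcal M^3)$. So no nonzero multiple of $\beta$ comes from $K_4(A_2)$. ∎

## 8. Sharpness of the dimensions

Beilinson conjectures that $K_n(k)_{\mathbb Q}=K_n^M(k)_{\mathbb Q}$ for fields $k$ of characteristic $p$. This would imply rational injectivity for discrete valuation rings with such residue fields, because every symbol is a residue. So dimension two in Theorem B(a) cannot be lowered without disproving that conjecture.

For finite residue fields, the three-dimensional examples are unconditionally minimal among rings essentially of finite type over $\mathbb Z$.

**Proposition 8.1.** Let $A$ be a regular local ring of a scheme of finite type over $\mathbb Z$ of dimension at most two. Then $K_n(A)_{\mathbb Q}\to K_n(F)_{\mathbb Q}$ is injective for all $n$.

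*Proof.* By Quillen's theorem and Theorem C, we may assume that $A$ has mixed characteristic $(0,p)$ and that $n\ge3$. The residue fields of $A/p$ are finite fields or global function fields. Their groups $K_n$ are torsion, by results of Quillen and Harder [H]. By localisation, $K_n(A)_{\mathbb Q}$ injects into $K_n(A[1/p])_{\mathbb Q}$.

The ring $A[1/p]$ is either $F$ or a Dedekind domain whose residue fields $L$ are number fields. It suffices to show that each transfer $K_n(L)\to K_n(A[1/p])$ has torsion image. This transfer factors through the map $K_n(L)\to K_n(A\otimes_{\mathbb Z}L)$ given by multiplication by the class of an $L$-point in
$$\widetilde K_0(A\otimes L)=\operatorname{Pic}(A\otimes L).$$

This Picard group is a quotient of the class group of the normalisation of $A\otimes\mathcal O_L$. That normalisation is a semilocal ring of a normal arithmetic surface. Its class group is torsion, because such surfaces are $\mathbb Q$-factorial [MB]. ∎
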